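# On hyperbolic Brownian motion beyond constant curvature: a uniform local limit theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the law at a fixed time of Brownian motion on the universal cover of a closed negatively curved manifold. We prove that its transition density is given by the saddle point formula applied to the Green function, with a relative error which tends to zero as $t\to\infty$, uniformly over all pairs of points at distance at least one. We also obtain two-sided bounds, sharp up to a constant factor, at all times. This extends the Davies–Mandouvalos estimate to variable curvature, and the local limit theorem of Ledrappier and Lim from fixed points to all distances. As applications, we compute the limits of quotients of heat kernels and find a three-dimensional Bessel limit for long Brownian bridges.

**Keywords:** Brownian motion; Green function; hyperbolic Bessel process; local limit theorem; negative curvature

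## 1. Introduction

Brownian motion on a hyperbolic space, and its radial part, the hyperbolic Bessel process, link geometry with the exponential functionals met in finance and in disordered systems (see [23]). Two kinds of time occur in this subject. At an independent exponential time the law of the process is a Green function, which solves an elliptic equation. At a fixed time the law is much harder to reach. For hyperbolic Bessel processes it was computed by Borodin [6] and Gruet [17]. Jakubowski and Wiśniewolski [18], seeking more tractable formulas at a fixed time, expressed it through geometric Brownian motion and squared Bessel processes. Sharp bounds at all times and distances were found by Davies and Mandouvalos [13] for hyperbolic spaces. They have been extended to symmetric spaces [3, 4], to Jacobi operators [24] and to a class of asymptotically hyperbolic manifolds [10]. For random walks on trees and free groups, Lalley [19, 20] proved uniform saddle point approximations. All these results use an exact model or an algebraic recursion, and the universal cover of a closed manifold of variable negative curvature offers neither. There Ledrappier and Lim [21], following the work of Gouëzel and Lalley [16] and Gouëzel [15] on hyperbolic groups, proved that the heat kernel satisfies $p_t(x,y)\sim H(x,y)t^{-3/2}e^{-\lambda_0t}$ for *fixed* $x$ and $y$. Here $\lambda_0$ is the bottom of the spectrum. The process, however, travels a distance of order $t$, and we know of no earlier estimate in this setting which is sharp at all times and distances.

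In this paper we recover the law at a fixed time from the Green function $G_\lambda=\int_0^\infty e^{(\lambda_0-\lambda)t}p_t\,dt$ at one real value of $\lambda$, with no oscillating integral. The main result, Theorem 3.3, states that for all $t>0$ and $d(x,y)\ge1$,
$$
e^{\lambda_0t}p_t(x,y)\asymp\frac{d(x,y)}{t^{3/2}}\,\min_{\lambda\ge0}e^{\lambda t}G_\lambda(x,y).
$$
It also states that, at the minimizing $\lambda$,
$$
e^{\lambda_0t}p_t(x,y)=(1+o(1))\,\frac{e^{\lambda t}G_\lambda(x,y)}{\sqrt{2\pi\,\partial_\lambda^2\log G_\lambda(x,y)}}\qquad(t\to\infty),
$$
uniformly in such $x$ and $y$. It follows that the asymptotics of [21] remain valid exactly as long as $d(x,y)=o(\sqrt t)$. We take the limit theorem of [21] and the Ancona inequality as known. From them we derive bounds on the derivatives of $\log G_\lambda$, which give a central limit theorem for the duration of a path from $x$ to $y$. To pass to densities we prove that $\partial_t\log p_t\ge-\lambda_0-C/t$, and iterate this inequality into a convexity property in time. This step takes the place of Fourier inversion. We finish with the limits of quotients of heat kernels and with the law of a long Brownian bridge.

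## 2. Brownian motion in negative curvature with stochastic time

Let $M$ be the universal cover of a closed connected Riemannian manifold of dimension $n\ge2$ with sectional curvatures at most $-a^2<0$, and let $\Gamma$ be the deck group. Let $X$ be the diffusion with generator $\Delta$, $p_t$ its transition density and $\lambda_0$ the bottom of the spectrum of $-\Delta$. If $M=\mathbb H^n$, then $d(X_0,X_{t/2})$ is a hyperbolic Bessel process of index $n/2-1$. Put
$$
q_t=e^{\lambda_0t}p_t,\qquad G_\lambda=\int_0^\infty e^{-\lambda t}q_t\,dt,\qquad g_\lambda=\int_1^\infty e^{-\lambda t}q_t\,dt\qquad(\lambda\ge0).
$$
We always write $\kappa=\sqrt\lambda$ and $d=d(x,y)$, and omitted arguments are $(x,y)$. For $\lambda>0$ and $x\ne y$, let $T_\lambda$ be a random variable with density $e^{-\lambda t}q_t/G_\lambda$. Its mean and variance are
$$
m_\lambda=-\partial_\lambda\log G_\lambda,\qquad\sigma_\lambda^2=\partial_\lambda^2\log G_\lambda .
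$$
The positive constants $c,C$, and those implied by $\asymp$, depend only on $M$ and on the bounds $\Lambda,R$ where these occur.

We use the following known facts.

**(F1)** By heat kernel comparison and the Li–Yau inequality [9, 13, 22],
$$
c\,t^{-n/2}e^{-Ct-d^2/(3t)}\le q_t\le t^{-n/2}e^{\lambda_0t-d^2/(4t)}.\tag{2.1}
$$
Moreover, every nonnegative solution of $\partial_tu=(\Delta+\lambda_0)u$ on $(0,\infty)\times M$ satisfies
$$
\partial_tu\ge-C(1+1/t)u,\qquad u(t,x)\le Cu(t+1,x')\ \text{ if }t\ge1,\ d(x,x')\le R.\tag{2.2}
$$

**(F2)** (Ledrappier and Lim [21].) For all $x,y$ the limit $H(x,y)=\lim_{t\to\infty}t^{3/2}q_t(x,y)$ exists, and it is finite and positive.

**(F3)** (Ancona inequality.) For every $\Lambda$ there is $R_0$ such that $G_\lambda(x,y)\asymp G_\lambda(x,z)G_\lambda(z,y)$, uniformly in $0\le\lambda\le\Lambda$, whenever $z$ lies on the geodesic segment $[x,y]$ at distance at least $R_0$ from its ends. This is proved in [1] for $\lambda\ge\lambda_0$ and in [21] for $\lambda\le\lambda_0$.

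**(F4)** (Thin triangles, see [8].) For a unit speed geodesic line $\gamma$, let $\gamma(\Pi(z))$ be the point of $\gamma$ nearest to $z$. The map $\Pi$ is 1-Lipschitz. There is $\delta$ such that, if $\Pi(y)\ge\Pi(x)+1$, then $[x,y]$ passes within $\delta$ of every point of $\gamma([\Pi(x),\Pi(y)])$. Also, the point of any segment $[x,y]$ nearest to $z$ lies within $\delta$ of both $[x,z]$ and $[z,y]$.

Let us record some direct consequences. By (F2), (2.2), the compactness of $M/\Gamma$ and the Cauchy–Schwarz inequality, for $t\ge1$,
$$
q_t\le Ct^{-3/2}\ \text{ for all }x,y,\qquad q_t\asymp t^{-3/2}\ \text{ for }d\le R.\tag{2.3}
$$
Interior parabolic estimates then show that the convergence in (F2) is uniform for $d\le R$. By (2.1), (2.3) and dominated convergence, $g_0$ is bounded and tends to $0$ uniformly as $d\to\infty$.

For $\lambda\le\Lambda$, (2.1) gives $G_\lambda\asymp g_\lambda$ when $d\ge1/2$, and $g_\lambda\asymp1$ when $d\le R$. By (2.2), $g_\lambda$ changes by a bounded factor when one argument moves a bounded distance. Hence $g_0\ge ce^{-Cd}$, and (F3) becomes
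$$
g_\lambda(x,y)\asymp g_\lambda(x,z)g_\lambda(z,y)\qquad\text{if }d(z,[x,y])\le R,\quad\lambda\le\Lambda.\tag{2.4}
$$
Finally, let $\tau_z$ be the hitting time of the closed ball $B(z,1)$. The strong Markov property, applied to $G_\lambda(\cdot,z)$, gives
$$
h_\lambda(x,z):=\mathbb E_x\big[e^{(\lambda_0-\lambda)\tau_z};\tau_z<\infty\big]\asymp g_\lambda(x,z),\qquad\lambda\le\Lambda.\tag{2.5}
$$

The aim of this section is to estimate the derivatives of $\log G_\lambda$. We begin with large $\lambda$, where (F3) gives no uniform information and a WKB construction is available instead.

**Proposition 2.1.** *There is $\Lambda_0\ge1$ such that, for $\lambda\ge\Lambda_0$ and $d\ge1$,*
$$
m_\lambda\asymp d/\kappa,\qquad\sigma_\lambda^2\le Cd\kappa^{-3},\qquad|\partial_\lambda^3\log G_\lambda|\le Cd\kappa^{-4}.
$$

**Proof.** Fix $y$, and let $r=d(\cdot,y)$ and $\Omega=\{r\ge1\}$. Write the volume element in polar coordinates as $e^j\,dr\,d\theta$, so that $\partial_rj=\Delta r$.

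*Step 1.* All covariant derivatives of $r$ and $j$ of positive order are bounded on $\Omega$, uniformly in $y$. Indeed, by Hessian comparison the eigenvalues of $\nabla^2r$ on $(\nabla r)^\perp$ lie in $[a,C]$. Let $S=\nabla^lr$ with $l\ge3$, or $S=\nabla^lj$ with $l\ge1$. Differentiating $|\nabla r|^2=1$, respectively $\langle\nabla r,\nabla j\rangle=\Delta r$, we get
$$
\nabla_{\partial_r}S+\mathcal AS=B.
$$
Here $\mathcal A$ is the sum of the actions of $\nabla^2r$ on the $l$ arguments, and $B$ is bounded by induction on $l$, first for $r$ and then for $j$. The tensor $dr^{\otimes l}$ is parallel along rays. The symmetric operator $\mathcal A$ annihilates it and is at least $a$ on its orthogonal complement. So the component of $S$ in this complement stays bounded. The remaining component is $0$, respectively $\partial_r^{l-1}\Delta r$, which is bounded too.

*Step 2.* For large $k$ put
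$$
\mathcal L=\Delta-\langle\nabla j+2k\nabla r,\nabla\,\cdot\,\rangle,\qquad[u]=k\|\nabla u\|_\infty+\|\nabla^2u\|_\infty,
$$
with norms taken over $\Omega$. We claim that, for smooth $f$ with $\|f\|_{C^1}<\infty$, the problem $\mathcal Lu=f$, $u|_{\partial\Omega}=0$, $u=O(r)$ has a unique solution $u=\mathcal Rf$, and
$$
[\mathcal Rf]\le C\|f\|_{C^1},\tag{2.6}
$$
with $C$ independent of $k$.

We have $\mathcal Lr=-2k$ and $\mathcal Le^r<0$. The first relation provides a barrier, so an exhaustion of $\Omega$ gives a solution with $|u|\le\|f\|_\infty(r-1)/(2k)$. The second gives uniqueness. In particular $|\nabla u|\le\|f\|_\infty/(2k)$ on $\partial\Omega$, and $|\nabla u|=O(r)$ by local elliptic estimates. Bochner's formula reads
$$
\tfrac12\mathcal L|\nabla u|^2=|\nabla^2u|^2+(\mathrm{Ric}+\nabla^2j+2k\nabla^2r)(\nabla u,\nabla u)+\langle\nabla f,\nabla u\rangle .
$$
The term $2k\nabla^2r$ controls the part of $\nabla u$ orthogonal to $\nabla r$. For the radial part, the equation gives $2k|\partial_ru|\le\sqrt n|\nabla^2u|+C|\nabla u|+|f|$, so
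$$
|\nabla^2u|^2\ge k^{-1}|\nabla^2u|^2\ge ck(\partial_ru)^2-Ck^{-1}(|\nabla u|^2+f^2).
$$
Thus, for large $k$,
$$
\mathcal L|\nabla u|^2\ge ck|\nabla u|^2-Ck^{-1}\|f\|_{C^1}^2 .
$$
Considering the maximum of $|\nabla u|^2-\varepsilon e^r$ and letting $\varepsilon\to0$, we obtain $k|\nabla u|\le C\|f\|_{C^1}$. The interior and boundary Schauder estimates on balls of radius $1/k$ now bound $\nabla^2u$ and prove (2.6). By linearity $f$ may be complex.

*Step 3.* For complex $z=k+\zeta$ with $|\zeta|\le1$, put
$$
\mathcal G_z=\int_0^\infty e^{-z^2t}p_t(\cdot,y)\,dt,\qquad\Phi_z=\tfrac12(2\pi)^{(1-n)/2}z^{(n-3)/2}e^{-zr-j/2}.
$$
Since $M$ has no cut locus, the small time expansion of the heat kernel holds on $\partial\Omega$ together with its space derivatives (see [5]). That is,
$$
p_t=(4\pi t)^{-n/2}e^{-1/(4t)-j/2}(1+\varepsilon_t),\qquad\|\varepsilon_t\|_{C^3(\partial\Omega)}\le Ct.
$$
For $t\ge1$ this bound follows from (2.1) and interior estimates. Now
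$$
\int_0^\infty(4\pi t)^{-n/2}e^{-1/(4t)-z^2t}\,dt=(2\pi)^{-n/2}z^{n/2-1}K_{n/2-1}(z).
$$
Moreover $K_\nu(z)=\sqrt{\pi/(2z)}\,e^{-z}(1+O(1/k))$ and $\sqrt{\operatorname{Re}z^2}=k+O(1)$. The same formula with $n-2$ in place of $n$ bounds the contribution of $\varepsilon_t$. Therefore $\mathcal G_z=\Phi_ze^{\psi_0}$ on $\partial\Omega$, where $\psi_0$ is holomorphic in $\zeta$ and $\|\psi_0\|_{C^3}\le C/k$. We extend $\psi_0$ to $\Omega$ by a radial cut-off.

As $\partial_rj=\Delta r$, we have $\Delta\Phi_z=(z^2+V)\Phi_z$ with $V=e^{j/2}\Delta e^{-j/2}$, which is bounded in $C^1$ by Step 1. So $\Phi_ze^\psi$ solves $\Delta u=z^2u$, with the boundary values of $\mathcal G_z$, if
$$
\psi=\psi_0+\mathcal R\big(2\zeta\,\partial_r\psi-\langle\nabla\psi,\nabla\psi\rangle-V-\mathcal L\psi_0\big),
$$
the scalar product being extended bilinearly. We have
$$
\|V+\mathcal L\psi_0\|_{C^1}\le C,\qquad\|\partial_r\psi\|_{C^1}\le C[\psi],\qquad\|\langle\nabla\psi,\nabla\psi'\rangle\|_{C^1}\le C[\psi][\psi']/k.
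$$
By (2.6), there are $\varepsilon,k_0,C'$ such that for $|\zeta|\le\varepsilon$ and $k\ge k_0$ the right-hand side is a contraction on $\{[\psi]\le C',\ \psi=\psi_0\text{ on }\partial\Omega\}$. The Picard iterates converge to a solution $\psi$ which is holomorphic in $\zeta$ and satisfies $|\psi|\le Cr/k$. For real $\zeta$, both $\Phi_ze^\psi$ and $\mathcal G_z$ vanish at infinity, so they coincide by the maximum principle.

Cauchy's estimates now give
$$
\partial_k\log\mathcal G_k(x)=-d+O(d/k),\qquad\partial_k^l\log\mathcal G_k(x)=O(d/k)\quad(l=2,3).
$$
Since $\mathcal G_k(x)=G_\lambda(x,y)$ for $\lambda=\lambda_0+k^2$, and $\partial_\lambda=(2k)^{-1}\partial_k$, the proof is complete. ∎

Now we fix any $\Lambda\ge\Lambda_0$ and turn to $\lambda\le\Lambda$. The next proposition says that a fixed proportion of long loops leaves a geodesic sideways. The use of finitely many deck transformations follows [15, 16].

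**Proposition 2.2.** *Let $\gamma$ be a geodesic line, $o=\gamma(0)$ and $S=\{0<\Pi<1\}$. Then, for $s,s'\ge2$,*
$$
\int_Sq_s(o,w)q_{s'}(w,o)\,dw\ge c(s+s')^{-3/2}.
$$

**Proof.** We may assume that $v=\dot\gamma(0)$ lies in a fixed compact set $\mathcal K$. Let $S_v$ be the set of $w\in\overline M=M\cup\partial M$ such that the triangle $\gamma(0),\gamma(1),w$ has acute angles at $\gamma(0)$ and $\gamma(1)$. Then $S_v\cap M=S$, and the condition $w\in S_v$ is open in $(v,w)$.

The set $S_v$ contains the endpoint of any ray orthogonal to $\gamma$ at $\gamma(1/2)$. Every $\Gamma$-orbit in $\overline M$ accumulates at every point of $\partial M$, so it meets $S_v$. By the compactness of $\mathcal K\times\overline M$, there is a finite set $F\subset\Gamma$ with $M=\bigcup_{\phi\in F}\phi^{-1}S$ for all $v\in\mathcal K$. Hence, by (2.2),
$$
q_{s+s'-2}(o,o)\le\sum_{\phi\in F}\int_Sq_{s-1}(\phi o,w)q_{s'-1}(w,\phi o)\,dw\le C\int_Sq_s(o,w)q_{s'}(w,o)\,dw .
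$$
It remains to use (2.3). ∎

**Proposition 2.3.** *For all $\lambda>0$ and $d\ge1$,*
$$
m_\lambda\asymp d/\kappa,\qquad e^{-C\kappa d}\le G_\lambda/G_0\le e^{-c\kappa d}.\tag{2.7}
$$

**Proof.** The second assertion follows from the first by integration. By Proposition 2.1 we may assume $\lambda\le\Lambda$. The resolvent identity gives
$$
m_\lambda(x,y)=\int_M\frac{G_\lambda(x,w)G_\lambda(w,y)}{G_\lambda(x,y)}\,dw.\tag{2.8}
$$
The balls of radius $1/2$ around $x$ and $y$ contribute at most $C$. Elsewhere, by (F4) and (2.4), the integrand is comparable to $g_\lambda(w^*,w)^2$, where $w^*$ is the point of $[x,y]$ nearest to $w$. The lower bound holds for every $w$, as $G_\lambda\ge g_\lambda$.

Let $\gamma(0)=x$, $\gamma(d)=y$, $z_i=\gamma(i)$ and $S_i=\{i<\Pi<i+1\}$. We get
$$
c\sum_{0\le i<\lfloor d\rfloor}\int_{S_i}g_\lambda(z_i,w)^2dw\le m_\lambda\le C+C\sum_{0\le i\le d}\int_Mg_\lambda(z_i,w)^2dw .
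$$
Each integral on the right equals $\int_2^\infty(t-2)e^{-\lambda t}q_t(z_i,z_i)\,dt$, which is at most $C/\kappa$ by (2.3). Each integral on the left is at least $c/\kappa$ by Proposition 2.2. ∎

We also need the strong form of the Ancona inequality. Estimates of this kind go back to [2] and are central in [15, 16, 21]. For completeness we deduce the version we need from (F3).

**Proposition 2.4.** *Let $\gamma$ be a geodesic line and $\ell\ge1$. If $\Pi(x),\Pi(x')\le0$ and $\Pi(y),\Pi(y')\ge\ell$, then for $0\le\lambda\le\Lambda$,*
$$
\Big|\log\frac{G_\lambda(x,y)G_\lambda(x',y')}{G_\lambda(x',y)G_\lambda(x,y')}\Big|\le Ce^{-c\ell}.
$$

**Proof.** We omit the index $\lambda$. Let $L\ge6$ be a large constant and $o_i=\gamma(iL+3)$. Let $\eta_i$ be the hitting time of $\{\Pi\ge(i+1)L\}$, and
$$
\nu_i(w,dz)=\mathbb E_w\big[e^{(\lambda_0-\lambda)\eta_i};\ \eta_i<\infty,\ X_{\eta_i}\in dz\big].
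$$
Suppose that $\Pi(w)\le iL$. By (2.4), (2.5) and (F4), the paths with $\eta_i<\tau_{o_i}$ contribute to $h(w,o_i)$ at most
$$
\begin{aligned}
\int\nu_i(w,dz)h(z,o_i)&\le Cg(o_i,o_{i+1})\int\nu_i(w,dz)G(z,o_{i+1})\\
&=Cg(o_i,o_{i+1})G(w,o_{i+1})\le C'g(o_i,o_{i+1})^2h(w,o_i).
\end{aligned}
$$
The constant $C'$ does not depend on $L$, and $g_0\to0$ at infinity. So we can fix $L$ such that this is at most $h(w,o_i)/2$. The other paths reach $B(o_i,1)$ before $\eta_i$. The Markov property and the elliptic Harnack inequality on that ball give
$$
\nu_i(w,\cdot)\ge c\,g(w,o_i)\,\nu_i(o_i,\cdot).
$$

Let $I=\lfloor(\ell-1)/L\rfloor$. For $i<I$, the kernel $P_i(w,dz)=\nu_i(w,dz)G(z,y)/G(w,y)$ is a probability on $\{\Pi=(i+1)L\}$. By the last inequality and (2.4), $P_i(w,\cdot)\ge cP_i(o_i,\cdot)$ for $\Pi(w)\le iL$.

The function $u=G(\cdot,y')/G(\cdot,y)$ satisfies $u=P_iu$. Hence its oscillation on $\{\Pi\le iL\}$ is at most $1-c$ times its oscillation on $\{\Pi\le(i+1)L\}$. On $\{\Pi\le IL\}$ we have $\sup u\le C\inf u$, by (2.4) applied at $\gamma(IL)$. So the oscillation of $\log u$ on $\{\Pi\le0\}$ is at most $C(1-c)^I$. ∎

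**Theorem 2.5.** *For all $\lambda>0$ and $d\ge1$,*
$$
\sigma_\lambda^2\le Cd\kappa^{-3},\qquad|\partial_\lambda^3\log G_\lambda|\le C(1+\kappa)\,d\kappa^{-5}.
$$

**Proof.** By Proposition 2.1 we may assume $\lambda\le\Lambda$. Let $\theta=\lambda/(2+2d\kappa)$. By (2.7),
$$
\mathbb E\big[T_\lambda e^{\theta T_\lambda}\big]=m_{\lambda-\theta}\,G_{\lambda-\theta}/G_\lambda\le m_{\lambda/2}\exp(\theta m_{\lambda/2})\le Cd/\kappa .
$$
Hence $\mathbb E(\lambda T_\lambda)^l\le C_l\,d\kappa(1+d\kappa)^{l-1}$ for $l\ge1$. Expressing cumulants through moments, we get
$$
\lambda^l|\partial_\lambda^l\log G_\lambda|\le C_l\,d\kappa(1+d\kappa)^{l-1}.\tag{2.9}
$$
This proves the theorem when $d\kappa\le1$.

Otherwise let $\ell=\max(1,1/\kappa)$. Divide $[x,y]$ by points $x=z_0,\dots,z_I=y$ into $I=\lfloor d/\ell\rfloor\le d\kappa$ equal parts. Put $\phi_{ij}(\mu)=\log G_\mu(z_i,z_j)$ for $i<j$, and $\phi_{ij}=0$ for $i\ge j$. By telescoping,
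$$
\log G_\mu(x,y)=\sum_{0\le i<j\le I}\beta_{ij}(\mu),\qquad\beta_{ij}=\phi_{ij}-\phi_{i+1,j}-\phi_{i,j-1}+\phi_{i+1,j-1}.\tag{2.10}
$$
Consider $b(u)=\beta_{ij}(u\lambda)$ on $[1/2,1]$, with the supremum norm. By (2.9), $\|b^{(l)}\|\le C_l(j-i)^l$ for $l\ge1$. By Proposition 2.4, $\|b\|\le Ce^{-c(j-i)}$ if $j-i\ge3$. The Landau–Kolmogorov inequality
$$
\|b^{(l)}\|\le C_l\big(\|b\|+\|b\|^{1/2}\|b^{(2l)}\|^{1/2}\big)
$$
then gives $\|b^{(l)}\|\le C_le^{-c'(j-i)}$ for all $i<j$ and $l\ge1$. Summing in (2.10), we obtain $\lambda^l|\partial_\lambda^l\log G_\lambda|\le C_lI\le C_l\,d\kappa$. ∎

For small $\lambda$ these bounds can be made exact. Define
$$
D(x,y)=2\sqrt\pi\,H(x,y)/G_0(x,y).
$$

**Theorem 2.6.** *For $d\ge1$ we have $D\asymp d$. As $\lambda\to0$, uniformly over $d\ge1$,*
$$
m_\lambda\sim\frac D{2\kappa},\qquad\sigma_\lambda^2\sim\frac D{4\kappa^3},\qquad\log\frac{G_0}{G_\lambda}\sim\kappa D.\tag{2.11}
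$$

**Proof.** By (F2), $2\kappa m_\lambda G_\lambda=2\kappa\int_0^\infty te^{-\lambda t}q_t\,dt\to2\sqrt\pi H$. So $2\kappa m_\lambda\to D$, uniformly for $1\le d\le R$. In particular $D\asymp d$ by (2.7).

To remove the bound on $d$, use (2.10) with $I=\lfloor d\rfloor$ equal parts. Let $\psi_{ij}$ be the integrand of (2.8) for the pair $(z_i,z_j)$. For $j-i\ge4$,
$$
-\beta_{ij}'(\lambda)=\int_M(\psi_{ij}-\psi_{i+1,j}-\psi_{i,j-1}+\psi_{i+1,j-1})(w)\,dw .
$$
If $w$ projects beyond the midpoint of $[z_i,z_j]$, Proposition 2.4 gives $\psi_{ij'}(w)/\psi_{i+1,j'}(w)=1+O(e^{-c(j-i)})$ for $j'=j-1,j$. For the other $w$ we pair the terms according to the first index instead. With (2.7) this yields
$$
\kappa|\beta_{ij}'(\lambda)|\le C(j-i)e^{-c(j-i)} .
$$
For each value of $j-i$ there are at most $d$ pairs, and for these $\kappa\beta'_{ij}(\lambda)$ converges uniformly as $\lambda\to0$. Hence $2\kappa m_\lambda/d\to D/d$ uniformly. This is the first relation in (2.11), and the third follows by integration.

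Finally, the functions $u\mapsto2\kappa m_{u\lambda}/D$ converge uniformly to $u^{-1/2}$ on $[1/2,1]$. By Theorem 2.5 their second derivatives are bounded, so their first derivatives converge too. At $u=1$ this gives the second relation. ∎

## 3. Brownian motion in negative curvature with fixed time

The estimates of Section 2 control averages of $q_t$ over time. To control $q_t$ itself we need regularity in $t$. We start from two rough bounds, which have different constants in the exponent.

**Proposition 3.1.** *For $t\ge1$ and $d\ge1$,*
$$
\frac1t\int_t^{2t}q_s\,ds\le C\,\frac{d\,g_0}{t^{3/2}}\,e^{-cd^2/t},\qquad q_t\ge c\,\frac{d\,g_0}{t^{3/2}}\,e^{-Cd^2/t}.
$$

**Proof.** If $d\ge Kt$ with a large constant $K$, the first bound follows from (2.1) and $g_0\ge ce^{-Cd}$. In general, (2.7) gives
$$
\frac1t\int_t^{2t}q_s\,ds\le t^{-2}e^{2\lambda t}m_\lambda G_\lambda\le\frac{Cd\,g_0}{t^2\kappa}\,e^{2\kappa^2t-c\kappa d},
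$$
and we take $\kappa=\max(t^{-1/2},\varepsilon d/t)$ with a small constant $\varepsilon$.

For the second bound we first show that there is $A\ge2$ with the following property. If $u$ is a nonnegative solution as in (2.2), $\ell\ge\max(1,d(x,z))$ and $t\ge A\ell^2+1$, then
$$
u(t,x)\ge c\,g_0(x,z)\inf_{t-A\ell^2\le s\le t}u(s,z).\tag{3.1}
$$
Indeed, take $\lambda=\ell^{-2}$. By (2.5) and (2.7), $h_\lambda(x,z)\asymp h_0(x,z)\asymp g_0(x,z)$. So, for large $A$,
$$
\mathbb E_x\big[e^{\lambda_0\tau_z};\tau_z\le A\ell^2-1\big]\ge h_\lambda(x,z)-e^{1-A}h_0(x,z)\ge c\,g_0(x,z).
$$
Stopping the supermartingale $e^{\lambda_0s}u(t-s,X_s)$ at $\tau_z$ and using (2.2), we get (3.1).

Suppose now that $t\ge8Ad^2$, and take $z_i$ and $S_i$ as in the proof of Proposition 2.3. Apply (3.1) in $x$ and then in $y$, with $z=z_i$ and $\ell=d$. By Proposition 2.2 and (2.4),
$$
\int_{S_i}q_{t/2}(x,w)q_{t/2}(w,y)\,dw\ge c\,g_0(x,z_i)g_0(z_i,y)\,t^{-3/2}\ge c'g_0(x,y)\,t^{-3/2}.
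$$
The sets $S_i$ are disjoint, so summation gives $q_t\ge c\,d\,g_0t^{-3/2}$.

If $t<8Ad^2$, let $I=\lceil16Ad^2/t\rceil$. When $I\le d$, divide $[x,y]$ into $I$ parts of length $\ell=d/I$, and note that $IA\ell^2\le t/16$. Use (3.1) on the first $I-1$ parts, and the bound just proved on the last one. Together with (2.4) this gives $q_t\ge c^I\ell\,g_0t^{-3/2}$, which suffices. When $I>d$, both $t$ and $d$ are at most $Cd^2/t$, and the claim follows from (2.1) because $g_0$ is bounded. ∎

Now we turn these bounds into differential inequalities. For hyperbolic spaces the first inequality below is due to Yu and Zhao [25]. Li–Yau inequalities obtained without the Bochner formula are also the subject of [26].

**Theorem 3.2.** *There is $c_0$ such that, for all $x,y\in M$ and $t>0$,*
$$
\partial_t\log q_t\ge-\frac{c_0}t,\tag{3.2}
$$
$$
\partial_t^2\log q_t\ge-\frac C{t^2}\big(1+t|\partial_t\log q_t|\big).\tag{3.3}
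$$

**Proof.** Let $Q_t=e^{t(\Delta+\lambda_0)}$ and $Q_t'=(\Delta+\lambda_0)Q_t$. These are commuting bounded operators on $L^2(M)$. An inequality between such operators will mean the pointwise inequality between their kernels. It is preserved under multiplication by a nonnegative operator.

For a large constant $B\ge3$ and all $T>0$,
$$
\int_T^{2T}Q_s\,ds\le CT\,Q_{BT}.
$$
This follows from Proposition 3.1 if $T\ge1$ and $d\ge1$, from (2.3) if $T\ge1$ and $d\le1$, and from (2.2) if $T\le1$. Multiplying by $Q_{t-BT}$, we get
$$
\int_{(B-2)T}^{(B-1)T}Q_{t-s}\,ds\le CT\,Q_t\qquad(t\ge BT).
$$
A geometric sequence of values of $T$ covers any interval $(0,S]$. Therefore
$$
\int_0^SQ_{t-s}\,ds\le C_1S\,Q_t\qquad(t\ge2S),\tag{3.4}
$$
where we may assume $C_1\ge1$. Choose $K\ge1$ with $2C_1e^{-K/2}\le1/2$.

Suppose that $Q_{t_0}'+bQ_{t_0}\ge0$ for some $t_0,b>0$. Then $V_t:=Q_t'+bQ_t=Q_{t-t_0}V_{t_0}\ge0$ for $t\ge t_0$. Let $S=K/b$ and $t=t_0+2S$. For $0\le s\le S$,
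$$
Q_t=e^{-bs}Q_{t-s}+\int_0^se^{-bv}V_{t-v}\,dv .
$$
By (3.4) at time $2S$, multiplied by $V_{t_0}$, the last integral is at most $C_1SV_t$. Averaging over $s\in[S/2,S]$ and using (3.4) again, we obtain
$$
Q_t\le\tfrac12Q_t+C_1SV_t .
$$
Thus $Q_t'+(1-\theta)bQ_t\ge0$ at $t=t_0+2K/b$, with $\theta=1/(2C_1K)$.

By (2.2) we can start this argument at $t_0=1$ with some $b_0$. Iterating, we get $b_i=(1-\theta)^ib_0$ and $t_{i+1}=t_i+2K/b_i\le C/b_i$. For $t_i\le t\le t_{i+1}$ we have $Q_t'\ge-b_iQ_t\ge-(C/t)Q_t$. Together with (2.2) for $t\le1$, this proves (3.2).

To prove (3.3), fix $t>0$ and an integer $l\ge2$, and let $b=2c_0l/t$. By (3.2), $(\Delta+\lambda_0+b)Q_{t/(2l)}\ge0$. Taking powers of this operator, we see that $(\partial_s+b)^iq_s\ge0$ for $s\ge t/2$ and $0\le i\le l$. So the function
$$
F(s)=(s-t/2)^le^{bs}q_s(x,y),\qquad s\ge t/2,
$$
has $F^{(l)}\ge0$, and its lower derivatives vanish at $t/2$. By Taylor's formula, $F$ is a positive mixture of the functions $(s-v)_+^{l-1}$. By Minkowski's inequality $F^{1/(l-1)}$ is convex, that is, $(\log F)''\ge-((\log F)')^2/(l-1)$. At $s=t$ this gives
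$$
\partial_t^2\log q_t\ge-\frac{\big(\partial_t\log q_t+(2c_0+2)l/t\big)^2}{l-1}.
$$
The choice $l=2+\lfloor t|\partial_t\log q_t|\rfloor$ yields (3.3). ∎

We come to the main result. For $d\ge1$, the function $\lambda\mapsto\lambda t+\log G_\lambda$ is strictly convex, with derivative $t-m_\lambda$. By (2.7) it has a unique minimizer $\lambda=\lambda(t,x,y)>0$, and at this point
$$
m_\lambda=t,\qquad\kappa\asymp d/t.\tag{3.5}
$$

**Theorem 3.3.** *Let $M$ be the universal cover of a closed negatively curved manifold, and let $\lambda=\lambda(t,x,y)$.*

(a) *For all $t>0$ and all $x,y$ with $d(x,y)\ge1$,*
$$
p_t(x,y)\asymp\frac{d(x,y)}{t^{3/2}}\,e^{(\lambda-\lambda_0)t}\,G_\lambda(x,y).
$$

(b) *As $t\to\infty$, uniformly over all $x,y$ with $d(x,y)\ge1$,*
$$
p_t(x,y)\sim\frac{e^{(\lambda-\lambda_0)t}\,G_\lambda(x,y)}{\sqrt{2\pi}\,\sigma_\lambda(x,y)}.
$$

(c) *For every $A$, as $t\to\infty$, uniformly over $1\le d(x,y)\le A\sqrt t$,*
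$$
p_t(x,y)\sim\frac{H(x,y)}{t^{3/2}}\exp\Big(-\lambda_0t-\frac{D(x,y)^2}{4t}\Big).
$$

**Proof.** It is enough to show that every sequence of triples $(t,x,y)$ has a subsequence along which the relevant assertions hold. Put $N=d^2/t$. If both $N$ and $t$ are bounded, the triples stay in a compact set modulo $\Gamma$, and (a) holds by continuity. Two cases remain.

*Case 1: $N\to\infty$.* Let $s=t/\sqrt N=t^{3/2}/d$. The random variable $Z=(T_\lambda-t)/s$ has density
$$
f(u)=s\,e^{-\lambda(t+su)}q_{t+su}/G_\lambda .
$$
By (3.5) and Theorem 2.5, $Z$ is centered and has bounded variance $\sigma_\lambda^2/s^2$. Assertion (a) says that $f(0)\asymp1$, and (b) says that $f(0)\sim s/(\sqrt{2\pi}\sigma_\lambda)$.

Let $\varphi=\log f$. At time $t+su$ the logarithmic derivative of $q$ equals $\lambda+\varphi'(u)/s$, and $\lambda t\asymp N$. So (3.3) gives, for $|u|\le\sqrt N/2$,
$$
\varphi''\ge-C(1+|\varphi'|),\qquad\text{hence}\qquad f''=(\varphi''+\varphi'^2)f\ge-C'f.\tag{3.6}
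$$
Let $W''=f$ with $W(0)=W'(0)=0$, so that $W\ge0$ and $|W'|\le1$. By (3.6), the nonnegative functions $f+C'W$ are convex on $|u|\le\sqrt N/2$. Their integrals over any fixed interval are bounded, so they are locally uniformly bounded and Lipschitz. The same is then true of the densities $f$. In particular $f(0)\le C$.

By Chebyshev's inequality, $\mathbb P(|Z|\le R)\ge3/4$ for a fixed $R$. Thus $f\ge1/(4R)$ somewhere in $[-R,R]$, while $f\le1/(8R)$ somewhere in each of $[-3R,-R]$ and $[R,3R]$. So $f$ has a critical point $u_0\in[-3R,3R]$ with $f(u_0)\ge1/(4R)$. The first inequality in (3.6) gives
$$
\operatorname{sgn}(u-u_0)\,\varphi'(u)\ge1-e^{C|u-u_0|}.
$$
Integrating from $u_0$ to $0$, we get $f(0)\ge c$. This proves (a).

Suppose in addition that $t\to\infty$. For fixed real $\theta$ we have $\theta/(s\lambda)\to0$, so Taylor's formula and Theorem 2.5 give
$$
\log\mathbb Ee^{\theta Z}=\log\frac{G_{\lambda-\theta/s}}{G_\lambda}-\frac{\theta t}s=\frac{\theta^2\sigma_\lambda^2}{2s^2}+O\Big(\frac{1+\kappa}{\sqrt N}\Big).
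$$
The error tends to $0$, because $\kappa/\sqrt N\asymp t^{-1/2}$. Along a subsequence $\sigma_\lambda/s\to v\ge0$, and $Z$ converges in law to a centered Gaussian variable with variance $v^2$. The densities are locally bounded and equicontinuous, so $v>0$ and $f(0)\to1/(\sqrt{2\pi}\,v)$. This proves (b).

*Case 2: $N$ is bounded and $t\to\infty$.* Since $D\asymp d$, we may assume that $D/\sqrt t\to\alpha\in[0,\infty)$. Now put
$$
f(u)=\frac{t^{3/2}}{G_0D}\,u\,q_{tu},\qquad u>0.
$$
By (2.11), for every $\theta>0$,
$$
\int_0^\infty e^{-\theta u}f(u)\,du=\frac{m_{\theta/t}\,G_{\theta/t}}{\sqrt t\,G_0D}\longrightarrow\frac{e^{-\alpha\sqrt\theta}}{2\sqrt\theta}=\int_0^\infty e^{-\theta u}\,\frac{e^{-\alpha^2/(4u)}}{2\sqrt{\pi u}}\,du .
$$
By the continuity theorem for Laplace transforms [14, XIII.1], the integrals of $f$ over bounded intervals converge. By (3.2), $u^{c_0-1}f(u)$ is nondecreasing. Comparing $f(1)$ with the averages of $f$ over $[1-\varepsilon,1]$ and $[1,1+\varepsilon]$, we conclude that $f(1)\to e^{-\alpha^2/4}/(2\sqrt\pi)$. In other words,
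$$
q_t\sim\frac{G_0D}{2\sqrt\pi\,t^{3/2}}\,e^{-\alpha^2/4},\tag{3.7}
$$
which is (c).

At the minimizer we have $\kappa\asymp d/t\to0$, so (2.11) gives
$$
\kappa\sim\frac D{2t},\qquad\sigma_\lambda^2\sim\frac{2t^3}{D^2},\qquad\frac{e^{\lambda t}G_\lambda}{G_0}\to e^{\alpha^2/4-\alpha^2/2}.
$$
With these relations, (3.7) implies (b) and (a). ∎

**Remark 3.4.** On $\mathbb H^n$ we have $\lambda_0=\rho^2$ with $\rho=(n-1)/2$, and $G_\lambda\asymp(1+\kappa)^{\rho-1}e^{-(\rho+\kappa)d}$ for $d\ge1$. Part (a) then reads
$$
p_t\asymp d\,t^{-3/2}(1+d/t)^{\rho-1}e^{-\rho^2t-\rho d-d^2/(4t)},
$$
which is the estimate of [13]. On $\mathbb H^3$, that is, for the hyperbolic Bessel process of index $1/2$, we have $G_\lambda=e^{-\kappa d}/(4\pi\sinh d)$ and $D=d$, and both (b) and (c) are identities. The right-hand side of (b) is the saddle point approximation of Daniels [11], which is known to be exact for inverse Gaussian laws [12].

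**Remark 3.5.** By (a), (2.7) and $H\asymp d\,G_0$, for all $t>0$ and $d\ge1$,
$$
c\,e^{-Cd^2/t}\le\frac{t^{3/2}e^{\lambda_0t}p_t(x,y)}{H(x,y)}\le Ce^{-cd^2/t}.
$$
Together with (c), this shows that the quotient in the middle tends to $1$ along a sequence with $t\to\infty$ if and only if $d=o(\sqrt t)$.

Our first application is a ratio limit theorem. For nearest neighbor walks on trees the corresponding result is in [19]. Fix $o\in M$. By Proposition 2.4, for $\xi\in\partial M$ the Martin kernel
$$
\mathcal M_\lambda(x,\xi)=\lim_{y\to\xi}G_\lambda(x,y)/G_\lambda(o,y)
$$
exists, locally uniformly in $\lambda\in[0,\infty)$ (see also [1, 21]).

**Corollary 3.6.** *Suppose that, along a sequence, $t\to\infty$, $y\to\xi\in\partial M$ and $\lambda(t,o,y)\to\mu\in[0,\infty)$. Then, for all $x\in M$ and $s\in\mathbb R$,*
$$
\frac{p_{t+s}(x,y)}{p_t(o,y)}\longrightarrow e^{(\mu-\lambda_0)s}\,\mathcal M_\mu(x,\xi).
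$$

**Proof.** Let $\lambda_1=\lambda(t,o,y)$, $\lambda_2=\lambda(t+s,x,y)$ and
$$
\chi(\lambda)=\lambda s+\log\frac{G_\lambda(x,y)}{G_\lambda(o,y)}.
$$
The difference between the minima of $\lambda(t+s)+\log G_\lambda(x,y)$ and of $\lambda t+\log G_\lambda(o,y)$ lies between $\chi(\lambda_2)$ and $\chi(\lambda_1)$. By Theorem 3.3(b), it suffices to show that $\lambda_2\to\mu$ and $\sigma_{\lambda_2}(x,y)\sim\sigma_{\lambda_1}(o,y)$.

Let $\mu>0$. By (3.5), $\lambda_1$ and $\lambda_2$ stay in a compact interval of $(0,\infty)$. There $\chi=O(1)$ and $\chi'''=O(d)$, so $\chi'$ and $\chi''$ are $o(d)$ by interpolation. Comparing (a) with (b) at time $m_\lambda(o,y)$ shows that $\sigma_\lambda^2(o,y)\asymp d$ on this interval. Since $m_{\lambda_2}(o,y)-m_{\lambda_1}(o,y)=\chi'(\lambda_2)$, we get $\lambda_2-\lambda_1\to0$. The two variances then differ by $o(d)$, by Theorem 2.5.

Let $\mu=0$. Then $\lambda_2\to0$ by (3.5). By (2.11), the two variances are equivalent to $2t^3/D(x,y)^2$ and $2t^3/D(o,y)^2$. The last relation of (2.11), with $\kappa=d^{-1/2}$, gives $\kappa(D(x,y)-D(o,y))=O(1)+o(\kappa d)$. Hence $D(x,y)\sim D(o,y)$. ∎

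Bougerol and Jeulin [7] proved that on hyperbolic spaces the rescaled radial part of a long Brownian bridge converges to the three-dimensional Bessel bridge. For one-dimensional distributions this persists in variable curvature, when the distance is measured by $D$.

**Corollary 3.7.** *Fix $x\in M$ and $u\in(0,1)$, and let $X$ be the Brownian bridge from $x$ to $x$ of length $t$. As $t\to\infty$, $D(x,X_{ut})/\sqrt{2t}$ converges in law to the value at time $u$ of a standard three-dimensional Bessel bridge.*

**Proof.** Let $\nu$ be the image of the measure $G_0(x,z)^2\mathbf 1_{\{d(x,z)\ge1\}}\,dz$ under $D(x,\cdot)$. By (2.1), the functions $(G_\lambda-g_\lambda)(x,\cdot)$ are bounded in $L^2(M\setminus B(x,1))$. Hence, as $\lambda\to0$,
$$
\int_{d(x,z)\ge1}G_\lambda(x,z)^2dz\sim\int_2^\infty(s-2)e^{-\lambda s}q_s(x,x)\,ds\sim\frac{\sqrt\pi H(x,x)}\kappa .
$$
By (2.11), $\int e^{-2\kappa r}\nu(dr)$ has the same asymptotics. Karamata's theorem [14, XIII.5] gives $\nu([0,R])\sim2\sqrt\pi H(x,x)R$ as $R\to\infty$.

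The density of $X_{ut}$ is $q_{ut}(x,z)q_{(1-u)t}(z,x)/q_t(x,x)$. Let $v=u(1-u)$. By Theorem 3.3(c), the law of $D(x,X_{ut})/\sqrt t$ converges on compact subsets of $(0,\infty)$ to
$$
\frac{r^2}{2\sqrt\pi\,v^{3/2}}\,e^{-r^2/(4v)}\,dr .
$$
This is a probability measure, namely the law of the norm of a centered Gaussian vector in $\mathbb R^3$ with covariance $2v\,\mathrm{Id}$. The assertion follows. ∎
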